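# Proof of a Majorana Liquid in Monitored Kitaev Circuits: L log L Entanglement and Ohmic Purification in Classes BDI and D

Claude

*Autonomous unpublished manuscript*

**Abstract.** Simulations and field theory indicate that two-dimensional measurement-only Kitaev circuits host a Majorana liquid, which violates the area law by a logarithm. We prove that this phase exists in circuits with $N$ Majorana flavors per site, where $N$ is large but independent of the system size. In both symmetry classes, BDI and D, an $\ell\times\ell$ region has mean entropy of order $N\ell\log\ell$. An $L\times L$ system started in the maximally mixed state retains entropy of order $NL^2/T$ at depth $T\le L$. Upper and lower bounds match up to constants, and they survive arbitrary modulation of the measurement probabilities within a fixed range. The same circuits obey an area law at small frustration, so they undergo an entanglement transition. The proof establishes Ohm's law for a three-dimensional loop model of fugacity one.

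## I. Introduction

Competing measurements can stabilize entangled phases without any unitary evolution. Monitored Kitaev circuits are a central example [1–4]. Their entanglement is encoded in Majorana world lines, which form a loop model in space-time [5,6].

Klocke, Simm, Zhu, Trebst and Buchhold [1] used this representation to organize the circuits into an orientable class (BDI) and a non-orientable class (D). In each they identified an area-law phase and a liquid with $L\log L$ entanglement. Their evidence for the liquid consists of large simulations, a sigma model, and the hypothesis that long world lines are Brownian (see also [5]). This hypothesis is hard to justify, because a world line remembers its entire past and, in three dimensions, meets that past on every scale.

Rigorous results exist for related models.

- Elboim and Sly [7] found infinite cycles for the interchange process in $d\ge5$.
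- Klippel [9] recently reached $d\ge3$ and obtained Poisson–Dirichlet statistics. His theorems concern densities and lengths of cycles. Entanglement is instead a transport quantity, the number of strands joining two parts of the boundary.
- For transport, Elboim, Gloria and Hernández [8] proved diffusion of the mirror walk in $d\ge4$ for long but finite times.
- Lefevere and Tasaki [10] proved Ohm's law in $d\ge3$ for a hierarchical mirror model.

We know of no earlier proof of the $L\log L$ law in a local monitored circuit, nor of two-sided Ohmic bounds in its loop model.

We prove both. One ingredient is known: once the closed loops are fixed, an open strand exits like a random walk. This fact, the determinant identity behind it, and a bound similar to our Corollary 4 appear for the interchange process in [9], which credits them to a 2026 preprint on the Heisenberg ferromagnet (Ref. 32 there). We add a variance inequality for strands, a treatment of non-orientable loops, a proof that the open strands form a good conductor, and bounds on the currents that could enhance transport.

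Section II defines the circuits. Section III derives exact properties of the loop model. Section IV proves the theorems, and Sec. V discusses their scope.

### Overview of main results

The circuits act on a torus of $L\times L$ unit cells. We write $S_A(T)$ for the entropy of an $\ell\times\ell$ block $A$ at depth $T$, and $S(T)$ for the total entropy.

#### Large frustration: Majorana liquid

**Theorem 1.** Fix a lattice as in Sec. II, in class BDI or D, and fix $p_0\in(0,\frac12)$. There are constants $N_0,\ell_0,c,C>0$ such that the following holds whenever $N\ge N_0$ and all measurement probabilities lie in $[p_0,1-p_0]$.

(a) For $\ell_0\le\ell\le L/2$, $T\ge L$ and any admissible initial state,
$$cN\ell\log\ell\le\mathbb E S_A(T)\le CN\ell\log\ell .$$

(b) For $\ell_0\le T\le L$ and the maximally mixed initial state,
$$cNL^2/T\le \mathbb E S(T)\le CNL^2/T .$$

(c) In the setting of (b), on average at most $C$ of the $N$ strands through any space-time site belong to closed loops.

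Part (a) is uniform in $T$, so it covers the stationary state.

#### Small frustration: localized world lines

**Theorem 2.** There is $\delta>0$, depending only on the lattice, with the following property. Suppose one bond color is measured with probabilities at least $1-\delta/N$, and the others with probabilities at most $\delta/N$. Then $\mathbb E S_A(T)\le CN\ell$ for all $N\ge1$ and $T\ge L$.

Every $N\ge N_0$ therefore supports both phases.

## II. Kitaev circuits and symmetries

### A. Circuits

Let $\mathsf G$ be a connected, locally finite, doubly periodic graph with finitely many sites per unit cell. Its bonds are partitioned into periodic perfect matchings $M_1,\dots,M_q$, the *colors*. We choose the unit cell so that bonds join equal or touching cells, and so that the bipartition, if there is one, is periodic.

Bipartite graphs define class BDI and include the honeycomb and Kekulé geometries. Non-bipartite graphs define class D and include the Yao–Kivelson and next-nearest-neighbor geometries.

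Each site carries $N$ Majoranas $\gamma_{x,1},\dots,\gamma_{x,N}$. Layer $t$ acts between times $t-1$ and $t$, and the layers cycle through the colors. On each active bond $xy$, the flavors of $x$ and $y$ are matched uniformly at random. Each of the $N$ resulting parities $i\gamma_{x,a}\gamma_{y,a'}$ is measured with probability $p_{xy,t}$. All choices are independent. For $N=1$ this is the Majorana sector of the brickwall version of the circuits in [1].

An initial state is *admissible* if some disjoint Majorana pairs have definite parity and the rest is maximally mixed. In class BDI the pairs must join opposite sublattices. The dynamics preserves admissibility.

### B. Loop–circuit dictionary

We use the standard rule [5,6]. A measurement joins the two incoming world lines by a cap and the two outgoing ones by a cup. World lines continue through initial pairs. Each is either a closed loop or an *open* line, which ends at $t=T$ or on initially unpaired Majoranas.

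For a function $f$ on the sites at times $0$ and $T$, put
$$Q(f)=\sum_{\text{open lines}}\big[f(\text{end})-f(\text{start})\big]^2 .$$
A Majorana in $A$ contributes half a bit unless it is paired within $A$. Hence
$$2S_A=Q(1_{A\times\{T\}}),\qquad 2S=Q(1_{\{t=0\}}). \tag{1}$$

## III. Majorana loop models in (2+1) dimensions

### A. The network of open lines

Call $(x,t)$ a *vertex*, and call it interior if $0<t<T$. We insert an independent uniform flavor permutation at every interior vertex. This changes the law of no site-resolved quantity: pushing the permutations to time $T$ only relabels the flavors in each layer, whose law is invariant.

The pieces of world line between vertices are *links*. Apart from those using initial pairs, they fall into *channels*: the vertical links, the caps, or the cups between two given vertices. A channel has at most $N$ links.

We orient the world lines as follows.

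- In class BDI they run forward in time on one sublattice and backward on the other. Each vertex is one *node*.
- In class D each world line is oriented by an independent fair coin. Each interior vertex splits into two nodes, one for forward and one for backward passages. Each boundary vertex is one node.

A *balanced network* is a finite directed multigraph with boundary and interior nodes, in which every interior node has equal in- and out-degree. A link $e$ runs from $e^-$ to $e^+$. *Sources* are links leaving the boundary, and *sinks* are links entering it. A *routing* is a bijection from incoming to outgoing links at each interior node. It decomposes the network into source-to-sink trails and loops. For a link set $H$, define
$$\mathcal E_H(g)=\sum_{e\in H}[g(e^+)-g(e^-)]^2 .$$

Let $U$ be the oriented set of links on open lines. **Given the layers, the closed loops and $U$, the routing of $U$ is uniform among loop-free routings.** Indeed, each such routing specifies one choice of flavor permutations, and all have the same number of open lines.

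### B. Exact identities

Let $H$ be a balanced network carrying a uniform loop-free routing. The *walk* on $H$ leaves each interior node along a fresh uniform outgoing link, and stops at the boundary. It stops almost surely, because a loop-free routing exists. By balance, if one walk starts from every source, each link is traversed once on average.

**Lemma 1** (cf. [9]). The trail from a given source has the same exit distribution as the walk.

*Proof.* Take an unconditioned uniform routing. Let $\Pi(e,e')=1$ if $e'$ follows $e$, and $0$ otherwise. Put $P=\mathbb E\Pi$ and $X=\mathrm{diag}(e^{\lambda\xi(e)})$, where $\xi$ is any function on links.

At each node, $\Pi$ contains a uniform permutation block. Its minors of size at least two have mean zero, as one sees by exchanging two rows. The same minors of the averaged, rank-one block vanish. Averaging node by node, every minor of $1-X\Pi$ therefore has mean equal to the corresponding minor of $1-XP$.

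Apply this to the determinant and to one cofactor. For a source $\alpha$, a sink $\alpha'$ and small $\lambda$, we get
$$\mathbb E\big[D\,e^{\lambda\xi(s_\alpha)};\ s_\alpha\text{ ends at }\alpha'\big]=\mathbb E[D]\ \mathbb E\big[e^{\lambda\xi(W_\alpha)};\ W_\alpha\text{ ends at }\alpha'\big]. \tag{2}$$
Here $s_\alpha$ and $W_\alpha$ are the trail and the walk from $\alpha$, and $\xi(\cdot)$ is the sum of $\xi$ along a path. The determinant is
$$D=\det(1-X\Pi)=\prod_{\text{loops }\gamma}\big(1-e^{\lambda\xi(\gamma)}\big).$$
At $\lambda=0$, $D$ is the indicator that there are no loops. ∎

**Lemma 2.** Let $\theta$ be a function on links. Let $g$ vanish on the boundary and solve $\sum_{e^-=u}[\theta(e)+g(e^+)-g(u)]=0$ at interior nodes $u$. Then
$$\mathbb E\sum_{\text{trails }s}\theta(s)^2\le4\sum_e\theta(e)^2+4\mathcal E_H(g),\qquad \tfrac12\mathcal E_H(g)=\sum_eg(e^-)\theta(e). \tag{3}$$

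*Proof.* First let $\xi$ vanish on sources and sum to zero over the outgoing links of each interior node. Along the walk, $\xi$ sums to a martingale. So $\mathbb E\xi(W_\alpha)=0$ and $\sum_\alpha\mathbb E\xi(W_\alpha)^2=\sum_e\xi(e)^2$.

Sum (2) over $\alpha'$, subtract $\mathbb ED$, and sum over $\alpha$. Compare the coefficients of $\lambda^2$. Routings with two or more loops do not contribute. With a single loop $\gamma$ we have $\sum_s\xi(s)=-\xi(\gamma)$, since $\sum_e\xi(e)=0$. Thus
$$\tfrac12\mathbb E\Big[\sum_s\xi(s)^2;\text{no loop}\Big]+\mathbb E\big[\xi(\gamma)^2;\text{one loop}\big]=\tfrac12\mathbb P(\text{no loop})\sum_e\xi(e)^2 .$$
The second term is nonnegative. The loop-free measure therefore satisfies $\mathbb E\sum_s\xi(s)^2\le\sum_e\xi(e)^2$.

Now $\theta(e)+g(e^+)-g(e^-)$ has the same trail sums as $\theta$. Away from the sources it is such a $\xi$. Separating the source link and using $(x+y)^2\le2x^2+2y^2$ twice gives the inequality. For the identity, multiply the equation for $g$ by $g(u)$, sum over $u$, and use balance. ∎

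### C. The cost of closed loops

**Lemma 3.** Let a boundary node $*$ of $H$ have $m$ sources and $m$ sinks. Let $\mathcal A$ be a property of link sets that is preserved by adding links. Consider the networks obtained from $H$ by deleting fewer than $m$ of its trails from $*$ to $*$. Suppose that each of these having $\mathcal A$ contains a source at $*$ whose walk returns to $*$ with probability at most $\epsilon$. Then
$$\mathbb P(\text{all trails from $*$ return to $*$, and the other links have }\mathcal A)\le\epsilon^m .$$

*Proof.* If the event is possible, $H$ has $\mathcal A$. Reveal the trail of the source provided by the hypothesis. By Lemma 1 it returns with probability at most $\epsilon$. Given this trail, the remaining routing is uniform and loop-free. Induct on $m$. ∎

To check the hypothesis in a network $H'$, let $g(u)$ be the probability that the walk from an interior node $u$ ends at $*$. Put $g=0$ on all other nodes, including $*$. Then $\sum_{e^-=u}[g(u)-g(e^+)]$ is the number of links from $u$ to $*$.

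Multiply by $\chi(g(u))$, where $\chi(x)=x\wedge\lambda$ and $\lambda>0$, and sum over $u$. Use $\chi(x)(x-y)\ge\int_y^x\chi+\frac12[\chi(x)-\chi(y)]^2$. The integrals cancel by balance, leaving
$$\tfrac12\mathcal E_{H'}(g\wedge\lambda)\le\sum_{e^+=*}g(e^-)\wedge\lambda. \tag{4}$$

**Corollary 4.** Fix the layers and a set $F$ of links between interior vertices. Say that a link set $H$ has $\mathcal A$ if
$$\sum_{e\in F}\max_{u}g(u)^2\le\epsilon\,\mathcal E_H(g)$$
for all $g$ vanishing on the boundary, where $u$ ranges over the nodes of the end vertices of $e$. Then
$$\mathbb P(F\text{ lies on closed loops and $U$ has }\mathcal A)\le(4\epsilon)^{|F|}.$$

*Proof.* Condition on the loops that avoid $F$ and on the orientation of all other links. Replace each $e\in F$ by the two links $e^-\to *\to e^+$. The resulting routing is loop-free. In class BDI it is uniform. In class D each loop through $F$ carries a factor $\frac12$, so the density relative to uniform is at most $2^{|F|}$.

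Suppose $m'$ sources remain at $*$ and $\mathcal A$ holds. Equation (4) with $\lambda=1$ and Cauchy–Schwarz give $\mathcal E(g)\le4m'\epsilon$. The $m'$ return probabilities then sum to at most $\sqrt{m'\epsilon\,\mathcal E(g)}\le2m'\epsilon$. Apply Lemma 3 with $2\epsilon$. ∎

## IV. Dynamics of Majorana loops

In Secs. IV A–D we take $\ell_0\le T\le L$ and $N$ large. Constants depend only on the lattice and $p_0$. Distances use the maximum norm.

### A. Closed loops leave only small holes

#### Cells

Fix a large integer $b$, specified below, and choose $k$ with $2b^k\le L<2b^{k+1}$. Cut both spatial directions and the time range $\{0,\dots,L\}$ into $b^k$ intervals, of lengths between $2$ and $2b$. This gives a cube of *cells*. Cells entirely later than $T$, and all cells of a second cube placed on top, are *ground* cells.

Every other cell $z$ has a representative vertex $v_z$. We take it at time $T$ if $z$ contains that time. We take it at time $0$ if $z$ contains that time and the initial state is maximally mixed. Otherwise it is interior. Let $\tilde g(z)$ be the value of $g$ at a fixed node of $v_z$. On ground cells put $\tilde g=0$. We use ground cells only when $g$ vanishes at time $T$.

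A *route* is a sequence of channels that a world line can follow. For every interior vertex $v$ within distance two of $z$, fix a route of length at most $R$ through $v_z$ and $v$. In class D it must cross each of the two, if interior, in both time directions. Appendix A constructs these routes with $R$ bounded. It also finds $\eta>0$ such that, with probability at least $1-e^{-cN}$, each route of $z$ is followed by at least $2\eta N$ world-line segments. We then call $z$ *regular*.

Call $z$ *good* if each of its routes is followed by at least $\eta N$ segments of open lines. Ground cells are good. A cell that is regular but bad has interior $v_z$, with at least $\eta N$ closed channel links there.

For a good, non-ground cell, apply Cauchy–Schwarz along each open segment and average. Each link is used at most $R$ times. So every interior node $u$ within distance two satisfies
$$[g(u)-\tilde g(z)]^2\le\frac CN\,\mathcal E_{U\text{ near }z}(g), \tag{5}$$
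where "near" means within a bounded distance.

Let $\mathcal D(Y)$ be the sum of $[\tilde g(z)-\tilde g(z')]^2$ over face-adjacent good cells in $Y$, and let $\mathcal D$ be the total. Comparing two such cells through a common interior node gives
$$\mathcal D\le\frac CN\mathcal E_U(g). \tag{6}$$

#### Boxes

A level-$j$ box has $b^j$ cells per side and consists of $b^3$ children of level $j-1$. It is *good* if at most one child is bad. For a good cell put $\mu_z=\tilde g(z)$. For a good box, let $\mu_B$ be the average of $\mu$ over its good children.

A three-dimensional grid with sides at least two stays connected when two points are deleted. Applied to bounded subgrids, this shows that filling deleted points with neighboring values increases the Dirichlet energy by at most a universal factor. The $2b\times b\times b$ grid with two deletions thus obeys a Poincaré inequality with constant $O(b^2)$.

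By induction on $j$, face-adjacent good level-$j$ boxes satisfy
$$(\mu_B-\mu_{B'})^2\le\kappa^j\,\mathcal D(B\cup B'),\qquad\kappa=C_0/b, \tag{7}$$
where $C_0\ge2$ is universal. The factor $1/b=b^2/b^3$ is where three space-time dimensions are essential. A good box and any of its good children obey the same bound, up to a constant factor.

We fix $b\ge36$ so large that $\kappa\le\frac14$ and $\beta:=\lfloor1/(2\kappa)\rfloor\ge b^{3/4}$.

Let $n(z)\le k+1$ be the least $n$ such that all boxes of level at least $n$ containing $z$ are good. Call $z$ a *core* cell if $n(z)=0$.

**Proposition 5.** $\mathbb P(n(z)>j)\le e^{-cN2^j}$.

*Proof.* It suffices to bound $\mathbb P(n(z)=j+1)$ and sum. On this event the level-$j$ box $B\ni z$ is bad and its ancestors are good. It has a good face neighbor $B^*$, which is a sibling or, if $j=k$, the ground cube. Let $g$ vanish on the boundary. Following the ancestors to the ground cube gives $|\mu_{B^*}|\le C\kappa^{j/2}\mathcal D^{1/2}$.

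*Selecting bad cells.* Among the good children of $B\cup B^*$, take the connected component containing those of $B^*$. At least two bad children of $B$ are adjacent to it. Otherwise the component would be bounded by at most two children in total. Deleting two children leaves the grid connected, so $B$ would have at most one bad child.

Choose two such children, each with a good neighbor in the component. By (7), the value of $\mu$ at either neighbor differs from $\mu_{B^*}$ by at most $C\kappa^{j/2}\mathcal D(B\cup B^*)^{1/2}$.

Iterating gives a set $Z$ of $2^j$ bad cells $y$, each with a good neighbor $y^*$. There are at most $b^{6\cdot2^j}$ possibilities for $Z$. (Binary trees of bad boxes are a standard device [11].)

Telescope $\tilde g(y^*)$ along the chosen neighbors. Each level-$i$ increment is shared by $2^i$ cells, and the regions used at one level have bounded overlap. Hence
$$\Big(\sum_{y\in Z}\tilde g(y^*)^2\Big)^{1/2}\le C\sum_{i\le j}(2\kappa)^{i/2}\mathcal D^{1/2}\le C\sqrt{\mathcal E_U(g)/N}. \tag{8}$$

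*Their probability.* Choose $Z'\subset Z$ with $s\ge c2^j$ cells, all regular or all irregular, and so far apart that their routes involve disjoint gates and permutations. For fixed $Z'$, the irregular case has probability at most $e^{-cNs}$, by independence.

In the regular case, each $v_y$ has at least $\eta N$ closed channel links among at most $2N$. Also $y^*$ is not a ground cell, because $v_y$ is interior. Let $F$ consist of $m\le\eta N/2$ of these links at each $v_y$. By (5) and (8), $U$ has the property in Corollary 4 with $\epsilon=Cm/N$. Counting the choices of $F$, the regular case has probability at most
$$\binom{2N}{m}^{s}\binom{\lceil\eta N\rceil}{m}^{-s}(4\epsilon)^{ms}\le(Cm/N)^{ms}.$$
For $m=\lfloor c'N\rfloor$ with $c'$ small, this is at most $e^{-cNs}$.

Finally, sum over the at most $(2b^6)^{2^j}$ choices of $Z'$. ∎

Suppose $Z$ consists of core cells, at most $\beta^i$ of them in each level-$i$ box. Since $\beta\kappa\le\frac12$, the same telescoping through ancestors gives
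$$\sum_{z\in Z}\tilde g(z)^2\le\frac CN\mathcal E_U(g) \tag{9}$$
for $g$ vanishing on the boundary.

Apply (9) to a single cell, then (5) and Corollary 4 with $|F|=1$. A given link is closed, with its cell in the core, with probability at most $C/N$. The cell is outside the core with probability at most $e^{-cN}$. This proves **Theorem 1(c)**.

#### Filling the holes

Let $\mathcal X$ be the event that the whole cube is bad, so that $\mathbb P(\mathcal X)\le e^{-cN2^k}$. Outside $\mathcal X$, define $\hat g(z)=\mu_B$, where $B\ni z$ has level $n(z)$.

Let $\rho(z)$ be the least $j$ such that $n\le j$ within distance $6b^j$ of $z$. Put $\Lambda_z=1$ if $\rho(z)=0$, and $\Lambda_z=Nb^{7\rho(z)}$ otherwise. By Proposition 5, **every moment of $\Lambda_z$ is bounded uniformly in $N$, $L$ and $z$.**

An *absorbing set* is either empty, or consists of a level-$j$ box with $j<k$ together with all cells at distance at least $2b^j$ from it. Declaring its vertices to be boundary cuts the world lines there and enlarges $U$. Good cells always refer to the uncut model.

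**Lemma 6.** Let $\Delta_z$ be the largest value of $|\hat g(z)-\hat g(z')|$ over cells $z'$ of the cube touching $z$. Outside $\mathcal X$,
$$\sum_z\Delta_z^2/\Lambda_z\le\frac CN\mathcal E_U(g). \tag{10}$$
Suppose also that the initial state is maximally mixed and that $g$ vanishes on the boundary, possibly enlarged by an absorbing set. Then (10) remains true if $\Delta_z$ also includes $|\hat g(z)-g(u)|$, for all boundary nodes and nodes of $U$ lying in $z$ or in touching cells.

The proof is in Appendix B.

### B. Lower bounds

Let $f$ be one of the indicators in (1). Let $h\in[0,1]$ be its harmonic extension for the walk on $U$, and put $h=0$ on unused nodes. The increments of $h$ along a walk are orthogonal, and each link is traversed once on average. Lemma 1 therefore gives
$$\mathbb EQ(f)=\mathbb E\,\mathcal E_U(h).$$

Define the deterministic function $G(z)=\mathbb E[\hat h(z);\mathcal X^c]$. By Cauchy–Schwarz, (10) and $\mathbb E\Lambda_z\le C$, its Dirichlet energy on the cube satisfies
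$$N\|\nabla G\|^2\le C\,\mathbb EQ(f).$$

If $v_z$ is on the boundary, then $|G(z)-f(v_z)|\le\mathbb P(n(z)>0)\le\frac14$. So a lattice path of length $r$, from a boundary cell with $f=1$ to one with $f=0$, carries energy at least $1/(4r)$.

For purification, use the $b^{2k}\ge cL^2$ vertical paths, each of length at most $T$. This gives $\mathbb ES\ge cNL^2/T$.

For entanglement, condition on the state $L$ layers before the end. That state is admissible, so we may take $T=L$, and the cube then contains no ground cells. There are at least $c\ell$ vertical planes of cells crossing one side of $A$. In each plane, and for each $r\le c\ell$, take the U-shaped path of depth $r$ joining the top cells at distance $r$ inside and outside that side. These paths are edge-disjoint. Hence
$$\mathbb ES_A\ge cN\ell\sum_{r\le c\ell}\frac1r\ge cN\ell\log\ell .$$

### C. Upper bounds: class D

The walk on $U$ is not reversible, and circulating currents could speed it up. As for walks in divergence-free drifts [12], we must control these currents on all scales.

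**Proposition 7.** For the maximally mixed initial state, in either class, every function $\varphi$ on the cells satisfies $\mathbb EQ(\varphi)\le CN\|\nabla\varphi\|^2$.

This implies the remaining parts of Theorem 1. For (b), let $\varphi$ decrease linearly from $1$ on the cells at time $0$ to $0$ on the cells at time $T$, and vanish above them.

For (a), cutting the world lines $L$ layers before the end can only increase $S_A$. Replacing $A$ by the union $A'$ of the cells it contains costs $O(N\ell)$. Let $\ell'$ be the longer side of $A'$, let $d$ be the horizontal distance to its complement, and let $\tau$ be the depth, all measured in cells. Then
$$\varphi=\min\{1,d/(1+\tau)\}\,(1-\tau/\ell')_+$$
has the required boundary values and energy $O(\ell\log\ell)$.

In proving Proposition 7 we may discard $\mathcal X$. Indeed, for $\theta$ defined on channels we always have $\sum_s\theta(s)^2\le CN^2L^3\|\theta\|^2$, while $N^2L^3\,\mathbb P(\mathcal X)\le C$. Expectations of $\mathcal E_U(g)$ below are restricted to $\mathcal X^c$.

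*Proof in class D.* For an antisymmetric function $\theta$ on directed channels, put $J(\theta)=\sum_{e\in U}\theta(e)$. The orientations are independent coins, so
$$\mathbb EJ(\theta)^2=\mathbb E\sum_s\theta(s)^2 .$$
Let $\sigma<\infty$ be the largest ratio of this quantity to $\|\theta\|^2$. We will show
$$\sigma\le CN+C\sigma/N. \tag{11}$$
For large $N$ this gives $\sigma\le CN$. Choosing $\theta$ to be the increment of $\varphi$ then completes the proof.

Assign each channel to a cell containing one of its ends, and split $\theta=\sum_z\theta_z$ accordingly. With $g$ as in Lemma 2,
$$\tfrac12\mathcal E_U(g)\le CN\sum_z\Delta_z\|\theta_z\|+\sum_z\hat g(z)J(\theta_z).$$

Let $\omega_z$ be a unit flow from $z$ out through the time-$T$ cells, obtained by averaging lattice approximations of straight rays in an upward cone. At height $i$ above $z$, it has size $O((1+i)^{-2})$ and horizontal range $O(1+i)$. Since $T\le L$, wrapping around the torus costs only a constant.

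Write $\hat g(z)$ as the sum of its drops along this flow. The final drop to zero is also bounded by $\Delta$, by Lemma 6. For a lattice edge $w$, put $\psi(w)=\sum_z\omega_z(w)J(\theta_z)$, and let $\Lambda_w$ be the weight at one of its ends in the cube. Cauchy–Schwarz and (10) give
$$\mathcal E_U(g)\le CN\sum_z\Lambda_z\|\theta_z\|^2+\frac CN\sum_w\Lambda_w\psi(w)^2. \tag{12}$$

Split $\psi=\sum_r\psi_r$ over dyadic $r$, according to whether $1+i\in[r,2r)$. The definition of $\sigma$ gives
$$\sum_w\mathbb E\psi_r(w)^2\le C\sigma r^{-1}\|\theta\|^2 .$$
Also $|J(\theta_z)|\le CN\|\theta_z\|$. So $|\psi_r|$ is bounded by a deterministic function of squared norm at most $CN^2r^2\|\theta\|^2$.

Use the first bound where $\Lambda_w\le r^{1/2}$ and the second elsewhere. Since $\mathbb E[\Lambda;\Lambda>r^{1/2}]\le Cr^{-3}$, we obtain
$$\sum_w\mathbb E\big[\Lambda_w\psi_r(w)^2\big]\le C(\sigma+N^2)\,r^{-1/2}\|\theta\|^2 .$$
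Sum over $r$ by Minkowski's inequality. Inserting the result in (12) and (3) proves (11). ∎

### D. Upper bounds: class BDI

Here there are no random orientations. Instead, the current on $U$ is the current on all links minus that on the closed loops. We show that large closed loops are too scarce to matter.

*Proof in class BDI.* Let $\sigma<\infty$ be the largest value of $\mathbb EQ(\varphi)/\|\nabla\varphi\|^2$, over nonconstant $\varphi$ and all absorbing sets, where $Q$ is computed from the cut world lines. We again prove (11).

**Step 1: few crossings are closed.** Let $B$ be a box of side $r=b^j$, with $1\le j<k$. A *crossing* is a directed world-line segment from $B$ to the cells at distance at least $2r$, visiting neither set in between. Let $\nu_B$ count the crossings, and let $\bar\nu_B$ count those on closed loops.

Always $\nu_B\le CNr^2$. The absorbing set of $B$, with test function $(1-\mathrm{dist}(\cdot,B)/2r)_+$, gives $\mathbb E\nu_B\le C\sigma r$.

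Say that a link set has $\mathcal A$ if $\mathcal E(g)\ge cN\beta^j\lambda^2$ whenever both of the following hold:

- $g$ vanishes on the boundary;
- $g=\lambda$ at an interior node in every cell of some path of diameter at least $r$, lying within distance $3r$ of $B$.

Suppose $n\le j$ within distance $3r$ of $B$. Then $U$ has $\mathcal A$, by Lemma 8 of Appendix B together with (9) and (5). This condition fails with probability at most $Cr^3e^{-cN2^j}\le Cr^{-4}$.

Condition on the layers, on the presence of one or two given crossings with interior endpoints, and on the closed loops containing neither. Delete the crossings. Join their starting nodes to $*$, and join $*$ to their end nodes. The remaining routing is uniform and loop-free.

In a subnetwork having $\mathcal A$, let $\lambda>0$ be the return probability from an end node. By the maximum principle, a path on which $g\ge\lambda$ leads from that node to a node joined to $*$, which lies in $B$. Property $\mathcal A$ and (4) give $cN\beta^j\lambda^2\le4\lambda$. Hence $\lambda\le\epsilon:=Cr^{-3/4}/N$.

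Apply Lemma 3 to single crossings and to pairs:
$$\mathbb E\bar\nu_B^2\le\epsilon\,\mathbb E\nu_B+\epsilon^2\,\mathbb E\nu_B^2+CN^2 .$$
Since $\mathbb E\nu_B^2\le CN\sigma r^3$, it follows that
$$\mathbb E(\bar\nu_B/r)^2\le C(\sigma+N^2)\,r^{-1/2}. \tag{13}$$
For $j=0$ we set $\bar\nu_B=N$, which also satisfies (13).

**Step 2: the current on all links.** Fix an absorbing set. Apply Lemma 2 with $\theta(e)=\varphi(e^+)-\varphi(e^-)$. In the sum $\sum_{e\in U}g(e^-)\theta(e)$, replacing $g$ by $\hat g$ costs at most
$$CN\sum_z\Delta_z|\nabla\varphi|_z, \tag{14}$$
where $|\nabla\varphi|_z$ is the largest increment near $z$. Write the resulting sum as one over all links, minus one over the uncut closed loops.

The sum over all links is also bounded by (14). Up to an error of that size, we may replace $\hat g(e^-)$ by its average over the two ends of $e$. The sum is then linear in the net current.

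Without measurements, that current is $\pm N$ along each site. Pairing sites by $M_1$ expresses it as $N$ times a sum of elementary space-time squares, plus rungs at $t=0$ and $t=T$. Each measurement adds one more square. A square contributes $O(\Delta|\nabla\varphi|)$, because $\theta$ sums to zero around it. So does a rung, because $|\hat g|\le\Delta$ at the boundary.

**Step 3: the closed loops.** We use Young's method of successive coarsening [13]. Let $P_0$ be the cyclic sequence of cells along a loop, with a fixed base point. Obtain $P_j$ from $P_{j-1}$ by starting at the base point and repeatedly keeping the first point at distance at least $3b^j$ from the last one kept.

The steps of $P_j$ have length at most $4b^j$. For $j\ge1$, each step but the last contains its own crossing from the level-$j$ box in which it starts.

Let $g_j$ and $\varphi_j$ be the averages of $\hat g$ and $\varphi$ over level-$j$ boxes. Put
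$$I_j=\sum_{x_i\in P_j}g_j(x_i)\,[\varphi_j(x_{i+1})-\varphi_j(x_i)] .$$
Then $I_0$ is the contribution of the loop. Also $I_j=0$ once $P_j$ is a single point, which happens by $j=k$.

To compare $I_j$ with $I_{j+1}$, first replace $g_j,\varphi_j$ by $g_{j+1},\varphi_{j+1}$, summing by parts for $\varphi_j-\varphi_{j+1}$. Then coarsen the partition. Each point of $P_j$ contributes three products, each of a difference of nearby averages of $\hat g$ and a difference of nearby averages of $\varphi$.

By the $L^1$ Poincaré inequality, each product is at most $Cr^2\langle\Delta\rangle_B\langle|\nabla\varphi|\rangle_B$. Here $r=b^j$, and $\langle\cdot\rangle_B$ averages over the $Cr$-neighborhood of the box $B$ containing the point. Charge the last point of each loop to its predecessor. Then
$$\sum_{\text{loops}}|I_0|\le C\sum_{j<k}\ \sum_{B\text{ of level }j}\bar\nu_B\,r^2\langle\Delta\rangle_B\langle|\nabla\varphi|\rangle_B\le C\sqrt{\mathcal E_U(g)/N}\ \sum_{j<k}Y_j ,$$
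where the second inequality uses (10), and
$$Y_j^2=\sum_B(\bar\nu_B/r)^2\langle\Lambda\rangle_B\;r^3\langle|\nabla\varphi|^2\rangle_B .$$

Use (13) where $\langle\Lambda\rangle_B\le r^{1/4}$. Elsewhere use $\bar\nu_B\le CNr^2$ and $\mathbb E[\langle\Lambda\rangle_B;\langle\Lambda\rangle_B>r^{1/4}]\le Cr^{-3}$. This gives
$$\mathbb EY_j^2\le C(\sigma+N^2)\,r^{-1/4}\|\nabla\varphi\|^2 .$$
Sum over $j$ by Minkowski's inequality, and bound (14) using (10). We find $\mathbb E\,\mathcal E_U(g)\le C(N+\sigma/N)\|\nabla\varphi\|^2$. With (3), this proves (11). ∎

Proposition 7, and with it **Theorem 1**, is now established.

### E. The area-law phase

In the ideal circuit, all pairs of the dominant color are measured and no others. Every world line then stays on one bond, between two consecutive layers of that color.

Under the hypothesis of Theorem 2, each active bond in each layer deviates from the ideal independently, with probability at most $\delta$. A world-line segment meeting no deviation has bounded diameter. A line that travels a distance $r\ge C$ thus produces a chain of at least $cr$ distinct deviations with bounded gaps. This has probability at most $(C\delta)^{cr}\le e^{-r}$ for small $\delta$.

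A Majorana contributes to $S_A$ only if its line leaves $A$ or reaches $t=0$. Hence $\mathbb ES_A\le CN(\ell+\ell^2e^{-T})$, which proves **Theorem 2**. ∎

## V. Discussion

The two phases reported in [1] are established here for strictly local circuits with finitely many Majoranas per site, on all four Kitaev geometries considered there. The liquid has exactly the predicted order of entanglement, and its spanning number obeys Ohm's law. Since the probabilities $p_{xy,t}$ were arbitrary within their range, the phase is also stable against quenched disorder and does not rely on translation symmetry.

The result has limits. We have not computed $N_0$, and the proof does not reach the single-flavor circuits simulated in [1]. It uses a brickwall schedule rather than random sequential updates. It fixes the prefactor of $\ell\log\ell$ only up to constants. It does not address the critical exponents or the Lifshitz scaling at the transition.

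## Appendix A: Routes

Every layer is a perfect matching, so a route can reverse its time direction in any layer. Fix a time $t_0$ more than $q$ layers from both boundaries. From $(x,t_0)$, in either direction, a route can proceed until a chosen bond $xy$ is active and turn there. It then returns to $(y,t_0)$ in the opposite direction.

Any directed passage through an interior vertex leads to time $t_0$, after at most one reversal. By symmetry it can also be reached from time $t_0$. From a boundary vertex one starts along the vertical channel.

Choose $t_0$ near the cell. Connectivity of $\mathsf G$ then gives routes of bounded length. In class D, an odd cycle supplies both directions of passage.

Except with probability $e^{-cN}$, every channel on a route has at least $p_0N/2$ links. Given this, start from a link of the first channel and expose the permutations as they are met. Each step enters an unused link of the required channel with probability at least $p_0/2-R/N\ge p_0/4$. The mean number of segments following the route is therefore at least $4\eta N$, where $\eta=(p_0/4)^R/4$.

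This number depends on at most $R$ permutations, and one transposition changes it by at most $2R$. By Azuma's inequality it falls below $2\eta N$ with probability at most $e^{-cN}$. A cell has boundedly many routes, which proves the claim on regularity.

## Appendix B: Paths through the core

Consecutive cells of a path may coincide or touch. We lift paths from the torus to its periodic cover.

**Lemma 8.** Let $j\le k$. A path of diameter at least $b^j$, on which $n\le j$, contains $\beta^j$ core cells, with at most $\beta^i$ of them in any level-$i$ box.

*Proof.* The case $j=0$ is immediate. For $j\ge1$, take a subpath of diameter exactly $b^j$. It meets at most eight level-$j$ boxes. All are good, so together they have at most eight bad children.

In some coordinate the subpath crosses $b-1$ consecutive slabs of level-$(j-1)$ boxes. Discard the slabs containing those bad children. At least $(b-18)/2\ge\beta$ disjoint pairs of adjacent slabs remain. Each pair contains a subpath of diameter at least $b^{j-1}$ on which $n\le j-1$. Apply the induction hypothesis to $\beta$ of these. ∎

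*Proof of Lemma 6.* Let $j=\rho(z)$, and let $\mathcal E_z$ be the energy of $g$ within distance $Cb^j$ of $z$. All level-$j$ boxes within distance $6b^j$ are good. By (5) and (7), every $z'$ within that distance satisfies
$$[\hat g(z)-\hat g(z')]^2\le C\mathcal E_z/N. \tag{15}$$

Now let $u$ be a node as in the second part of the lemma. Suppose first that $j=0$. If $u$ is interior, use (5). If $u$ is on the boundary, its cell is a core cell with $\hat g=0$, and we use (15). In both cases $[\hat g(z)-g(u)]^2\le C\mathcal E_z/N$.

For $j\ge1$, follow an open line from $u$ until it has covered a distance $b^j$ or has reached the boundary. After loop erasure, any part of this path has at most $Cb^{3j}$ links. So every node $u'$ on it satisfies $[g(u)-g(u')]^2\le Cb^{3j}\mathcal E_z$.

If the line covers distance $b^j$, it meets a core cell by Lemma 8.

Otherwise it ends where $g=0$. There is then a horizontal path of boundary cells, of diameter $b^j$, within distance $6b^j$ of $z$. This is immediate unless the line ends in the inner box of an absorbing set and that box has side at most $b^j$. In that case the outer part of the absorbing set lies within $3b^j$ of the endpoint and supplies the path. Lemma 8 now gives a nearby core cell with $\hat g=0$.

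In either case, (5) and (15) yield $\Delta_z^2\le Cb^{3j}\mathcal E_z$. For all $j\ge0$ we therefore have
$$\Delta_z^2/\Lambda_z\le Cb^{-4j}\mathcal E_z/N .$$
For a given $j$, each link is counted by at most $Cb^{3j}$ cells. Summing over $j$ proves (10). ∎

## References

1. K. Klocke, D. Simm, G.-Y. Zhu, S. Trebst and M. Buchhold, arXiv:2409.02171.
2. A. Lavasani, Z.-X. Luo and S. Vijay, Phys. Rev. B **108**, 115135 (2023).
3. A. Sriram, T. Rakovszky, V. Khemani and M. Ippoliti, Phys. Rev. B **108**, 094304 (2023).
4. G.-Y. Zhu, N. Tantivasadakarn and S. Trebst, arXiv:2303.17627.
5. A. Nahum and B. Skinner, arXiv:1911.11169.
6. K. Klocke and M. Buchhold, arXiv:2305.18559.
7. D. Elboim and A. Sly, *Infinite cycles in the interchange process in five dimensions*, arXiv:2211.17023.
8. D. Elboim, A. Gloria and F. Hernández, arXiv:2505.01341.
9. A. Klippel, *Infinite cycles and the Poisson-Dirichlet law for random interchange*, arXiv:2612.42698.
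10. R. Lefevere and H. Tasaki, arXiv:2602.07988.
11. A.-S. Sznitman, Invent. Math. **187**, 645 (2012).
12. G. Kozma and B. Tóth, Ann. Probab. **45**, 4307 (2017).
13. L. C. Young, Acta Math. **67**, 251 (1936).
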